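# Arbitrarily long strong chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, consistently, there are chains of any prescribed length in ${}^{\omega_1}\omega_1$ that are strictly increasing modulo finite sets. The same holds for strong chains of subsets of $\omega_1$. Both results extend to $\theta^+$ modulo sets of size $<\theta$, for every regular $\theta$. We also prove ZFC theorems showing that $\theta^+$ cannot be replaced by a larger successor cardinal or, for sets, by any larger cardinal.

## 1. Introduction

Let $\theta<\kappa$ be infinite cardinals. A sequence $\langle f_\alpha:\alpha<\lambda\rangle$ in ${}^\kappa\kappa$ is a *$\theta$-chain* if
$$|\{i<\kappa: f_\alpha(i)\ge f_\beta(i)\}|<\theta\qquad(\alpha<\beta<\lambda).$$
A sequence $\langle X_\alpha:\alpha<\lambda\rangle$ of subsets of $\kappa$ is a *$\theta$-chain* if
$$|X_\alpha\setminus X_\beta|<\theta\quad\text{and}\quad|X_\beta\setminus X_\alpha|=\kappa\qquad(\alpha<\beta<\lambda).$$
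For $\theta=\omega$ and $\kappa=\omega_1$ these are called *strong chains*.

**Previous results.** Hajnal and Szentmiklóssy asked whether strong chains of length $\omega_2$ are consistent. Koszmider proved that they are, for sets [K1] and then for functions [K2]. Veličković and Venturi [VV] gave another proof for functions. For sets, length $\omega_3$ was claimed in a preprint of Irrgang [Ir], and was obtained by Asperó and Gallart [AG] using side conditions of two types. I know of no earlier construction of length $\omega_3$ for functions or of length $\omega_4$ for sets.

In the other direction, Shelah [S1] proved that ${}^{\theta^{++}}\theta^{++}$ has no $\theta$-chain of length $\theta^{+3}$. Inamdar [In] extended this to subsets of $\theta^{++}$, and to subsets of larger cardinals under hypotheses on meeting numbers. He also proved [In, Theorem B] that ${}^\kappa\kappa$ has no $\theta$-chain of length $\kappa^+$ when $\kappa>\theta$ is a limit cardinal with $\kappa\neq\aleph_\kappa$.

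The introduction of [In] records as open whether Koszmider's chains can be made longer. Its Question 1.7 asks for the possible lengths of $\theta$-chains in ${}^\kappa\kappa$ in general.

**New results.** Our main theorem settles the first problem for all lengths.

**Theorem A.** *Let $\theta$ be regular, with $\theta^{<\theta}=\theta$ and $2^\theta=\theta^+$. Let $\lambda\ge\theta^{++}$ be regular. There is a ${<}\theta$-closed, $\theta^{++}$-c.c. forcing that preserves all cardinals and cofinalities and adds*

- *a $\theta$-chain of length $\lambda$ in ${}^{\theta^+}\theta^+$, and*
- *a $\theta$-chain of length $\lambda$ of subsets of $\theta^+$.*

*If $\theta=\omega$, the forcing is proper. If GCH holds in the ground model, then $2^{\theta^+}=\lambda$ in the extension.*

Thus strong chains of any length can be added over any model of CH. The special case $\lambda=\theta^{++}$ also answers Problem 3 of [S1] at successors of regular cardinals.

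**Theorem B (ZFC).** *Suppose $\theta^+<\kappa$.*

1. *There is no $\theta$-chain of subsets of $\kappa$ of length $\kappa^+$.*
2. *If $\kappa$ is a successor cardinal, or $\kappa\ge\beth_\omega(\theta)$, there is no $\theta$-chain in ${}^\kappa\kappa$ of length $\kappa^+$.*

Part (1) removes all cardinal-arithmetic hypotheses. Part (2) is a smaller gain. The successor cases not already covered by Theorems A–C of [In] are the successors of fixed points of the aleph function, and the use of the Revised GCH is indicated in [S1].

Theorems A and B, together with [In, Theorem B], give a dichotomy.

**Corollary.** *Assume GCH, and let $\theta<\kappa$ with $\theta$ regular. Some cardinal-preserving extension has a $\theta$-chain of subsets of $\kappa$ of length $\kappa^+$ if and only if $\kappa=\theta^+$. In that case every length is possible. The same holds for chains in ${}^\kappa\kappa$, provided $\kappa\ne\aleph_\kappa$.*

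Two cases of the general question are not decided here: $\kappa=\theta^+$ with $\theta$ singular, and, for functions, $\kappa=\aleph_\kappa<\beth_\omega(\theta)$.

**Method.** The key idea of [S1] is *rounding*: one replaces an ordinal by its position relative to a small set. Section 2 uses this as Shelah does, to prove Theorem B. For Theorem A we use rounding constructively. Ordinals outside an elementary submodel are rounded to a small set inside it, and then spread out to restore strict monotonicity (Lemma 5).

The side conditions are the symmetric systems of Todorcevic [T] and Asperó–Mota [AM]. Only some of their models are active, in the spirit of the markers of [AM]. The requirement that a model orders its own indices at all coordinates above its height comes from [K2] and [VV]. The new ingredients are Lemma 5 and clauses (P2) and (P4) below. These clauses make a condition decide each of its coordinates on entire models, in a way that the higher active models can see.

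## 2. Rounding in ZFC

The first lemma is Shelah's argument, written with Inamdar's convex equivalence relations. We arrange that $\alpha$ and $\beta$ do not depend on $\rho$.

**Lemma 1.** *Let $\lambda>\theta$ be regular. Let $f_\alpha:\kappa\to\kappa$, for $\alpha<\lambda$, satisfy $|\{i:f_\alpha(i)>f_\beta(i)\}|<\theta$ whenever $\alpha<\beta$. Let $\mathcal F$ be a family of fewer than $\lambda$ pairs $(I,s)$ of subsets of $\kappa$.*

*Then there are $\alpha<\beta$ such that for every cardinal $\rho\in[\theta,\lambda)$ there is $Z\in[\kappa]^{\le\rho^+}$ with the following property. If $(I,s)\in\mathcal F$, $|I|,|s|\le\rho$ and $I\cap Z=\emptyset$, then*
$$|\{i\in I:f_\alpha(i)\in s\text{ and }f_\alpha(i)<f_\beta(i)\}|<\theta .$$

*Proof.* Put $f^s_\alpha(i)=\min((s\cup\{\kappa\})\setminus f_\alpha(i))$. For $(I,s)\in\mathcal F$, call $\alpha,\beta$ equivalent if $f^s_\alpha$ and $f^s_\beta$ differ at fewer than $\theta$ points of $I$. The classes are intervals of $\lambda$. So either one class is a final segment, or the minima of the classes form a club. Hence there is a club $C$ on which each of these relations is either total or equality. Enumerate $C$ increasingly as $\langle\alpha_\varepsilon:\varepsilon<\lambda\rangle$, and put $\alpha=\alpha_0$, $\beta=\alpha_1$.

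Given $\rho$, let $Z$ be the union of the sets $\{i:f_{\alpha_\varepsilon}(i)>f_{\alpha_{\varepsilon'}}(i)\}$ for $\varepsilon<\varepsilon'<\rho^+$. Suppose $(I,s)$ violates the conclusion. Then $\alpha_0$ and $\alpha_1$ are inequivalent, so the $\alpha_\varepsilon$ are pairwise inequivalent. The sets
$$Y_\varepsilon=\{(i,j)\in I\times s:j<f_{\alpha_\varepsilon}(i)\}\qquad(\varepsilon<\rho^+)$$
increase with $\varepsilon$, because $I\cap Z=\emptyset$. They are distinct, because $Y_\varepsilon$ determines $f^s_{\alpha_\varepsilon}\restriction I$. This contradicts $|I\times s|\le\rho$. ∎

The next lemma immediately implies Theorem B(1).

**Lemma 2.** *Let $\lambda>|A|$ be regular. Let $X_\alpha\subseteq A$, for $\alpha<\lambda$, satisfy $|X_\alpha\setminus X_\beta|<\theta$ whenever $\alpha<\beta$. Then there is $\alpha_0$ such that $|X_\beta\setminus X_\alpha|\le\theta^+$ whenever $\alpha_0\le\alpha<\beta$.*

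*Proof.* Take a counterexample with $\kappa=|A|$ least, allowing $\lambda$ to vary, and assume $A=\kappa$. Clearly $\kappa\ge\theta^{++}$. Passing to a cofinal subsequence, we may assume $|X_\beta\setminus X_\alpha|>\theta^+$ for all $\alpha<\beta$.

Suppose first that $\kappa=\theta^{++}$. Take a cofinal family $\mathcal I\subseteq[\kappa]^{\le\theta}$ of size $\kappa$, closed under removing initial segments. Apply Lemma 1 to the characteristic functions of the $X_\alpha$, with $\mathcal F=\{(I,\{0\}):I\in\mathcal I\}$ and $\rho=\theta$. We get $\alpha<\beta$ and a bounded set $Z$. But $X_\beta\setminus X_\alpha$ is unbounded, so some $I\in\mathcal I$ lying above $Z$ contains $\theta$ of its points. This is a contradiction.

Now suppose $\kappa>\theta^{++}$. By minimality, the conclusion holds for $\langle X_\alpha\cap\gamma:\alpha<\lambda\rangle$ for each $\gamma<\kappa$. Since $\lambda>\kappa$ is regular, one $\alpha_0$ works for all $\gamma$. Put $\beta=\alpha_0+\theta^{+3}<\lambda$ and $Y=X_\beta\setminus X_{\alpha_0}$. Every proper initial segment of $Y$ has size at most $\theta^+$, so $|Y|\le\theta^{++}$.

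For $\alpha_0\le\alpha<\alpha'<\beta$, the set $Y$ contains all but fewer than $\theta$ points of $X_{\alpha'}\setminus X_\alpha$. Hence $\langle X_{\alpha_0+\xi}\cap Y:\xi<\theta^{+3}\rangle$ is a counterexample on $Y$, contrary to minimality. ∎

*Proof of Theorem B(2).* Suppose $\langle f_\alpha:\alpha<\kappa^+\rangle$ is a $\theta$-chain.

First let $\kappa=\nu^+$, so $\nu>\theta$. Partition $\kappa$ into $\kappa$ blocks $I^\eta$ of size $\nu$. Write each block and each $\gamma<\kappa$ as increasing unions
$$I^\eta=\bigcup_{\xi<\operatorname{cf}\nu}I^\eta_\xi,\qquad \gamma=\bigcup_{\xi<\operatorname{cf}\nu}s^\gamma_\xi$$
of sets of size $<\nu$. Apply Lemma 1 to the family of all pairs $(I^\eta_\xi,s^\gamma_\xi)$, obtaining $\alpha<\beta$.

For each $\eta$ choose $\gamma<\kappa$ with $f_\alpha[I^\eta]\subseteq\gamma$. The sets $\{i\in I^\eta_\xi:f_\alpha(i)\in s^\gamma_\xi\}$ increase with $\xi$, and their union has size $\nu>\theta$. So one of them has size at least $\theta$. Choose such a $\xi$ for each $\eta$. For $\kappa$ many $\eta$, both sets in the chosen pair have size at most one fixed $\rho\in[\theta,\nu)$. The corresponding $Z$ has size at most $\nu$, so it misses one of these blocks. Since $f_\alpha(i)<f_\beta(i)$ for all but fewer than $\theta$ many $i$, this contradicts Lemma 1.

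Now let $\kappa\ge\beth_\omega(\theta)$. The Revised GCH [S2] says that for every sufficiently large regular $\rho<\beth_\omega(\theta)$ there is $\mathcal S\subseteq[\kappa]^\rho$ of size $\kappa$ such that each member of $[\kappa]^{\rho}$ is covered by fewer than $\rho$ members of $\mathcal S$. Fix such $\rho\ge\theta$ and $\mathcal S$. Partition $\kappa$ into blocks of size $\rho$, and apply Lemma 1 to all pairs consisting of a block and a member of $\mathcal S$. Since $\rho^+<\kappa$, some block $I$ misses $Z$. Since $\rho$ is regular, some $s\in\mathcal S$ contains $f_\alpha(i)$ for $\rho$ many $i\in I$. This again contradicts Lemma 1. ∎

## 3. Symmetric systems

From now on $\theta$ and $\lambda$ are as in Theorem A, and $\kappa=\theta^+$. *Small* means of size $<\theta$. For a function $w$, we write $w\restriction M$ for its restriction to $M\cap\operatorname{dom}w$.

A *model* is an $N\prec(H(\lambda),\in)$ of size $\theta$ that includes $\theta+1$ and is closed under small sequences. Its *height* is the ordinal $\delta_N=N\cap\kappa$. We use the following standard facts.

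- If $x\in N$ and $|x|\le\theta$, then $x\subseteq N$. If $x$ is also a set of ordinals, every initial segment of $x$ belongs to $N$.
- A small union of members of $N$ belongs to $N$.
- An isomorphism $\Psi:N\to N'$ between models is unique if it exists, and fixes $\delta_N$ pointwise. It satisfies $\Psi(x)=\Psi[x]$ when $|x|\le\theta$, and it sends models in $N$ to models of the same height.

A *symmetric system* is a small set $\mathcal N$ of models such that, for all $M,N,N'\in\mathcal N$:

- **(S1)** If $\delta_N=\delta_{N'}$, there is an isomorphism $\Psi_{N,N'}:N\to N'$, and it fixes $N\cap N'$ pointwise.
- **(S2)** If $\delta_M<\delta_N$, then $M$ belongs to some member of $\mathcal N$ of height $\delta_N$.
- **(S3)** If $M\in N$ and $\delta_N=\delta_{N'}$, then $\Psi_{N,N'}(M)\in\mathcal N$.

The next two lemmas are standard for $\theta=\omega$; see [AM].

**Lemma 3.** *If $M,N\in\mathcal N$, $\delta_M<\delta_N$ and $x\in M\cap N$, then $x$ belongs to a member of $\mathcal N\cap N$ of height $\delta_M$.*

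*Proof.* Choose $N'\in\mathcal N$ of height $\delta_N$ with $M\in N'$. Then $\Psi_{N',N}$ fixes $x$, so $x\in\Psi_{N',N}(M)$. ∎

**Notation.** Fix $N\in\mathcal N$ and put $\delta=\delta_N$. Call a model *low* if its height is $<\delta$, and *high* otherwise. Let $\mathcal N_\delta$ be the set of members of $\mathcal N$ of height $\delta$, and put
$$U=\bigcup\mathcal N_\delta,\qquad \pi=\bigcup_{N'\in\mathcal N_\delta}\Psi_{N',N}.$$
By (S1) and uniqueness of isomorphisms, $\pi:U\to N$ is a function, and it is the identity on $N$. By (S2) and (S3), the low members of $\mathcal N$ are exactly the $M\in U$ with $\pi(M)\in\mathcal N\cap N$. For each of them, $\pi\restriction M$ is an isomorphism onto $\pi(M)$. By Lemma 3,
$$U\cap Q=\bigcup\{N'\in\mathcal N_\delta:N'\subseteq Q\}\quad\text{for every high }Q\in\mathcal N. \tag{1}$$

**Lemma 4.** *Let $\mathcal M\in N$ be a symmetric system including $\mathcal N\cap N$. Then*
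$$\mathcal N^*=\mathcal N\cup\{M\in U:\pi(M)\in\mathcal M\}$$
*is a symmetric system including $\mathcal M$.*

*Proof.* The set $\mathcal N^*$ is small and includes $\mathcal M$. Its high members are those of $\mathcal N$. Its low members are exactly the $M\in U$ with $\pi(M)\in\mathcal M$. We need only check instances involving a low model.

(S1) Let $M_1,M_2$ be low and of equal height. The required isomorphism is
$$(\pi\restriction M_2)^{-1}\circ\Psi_{\pi(M_1),\pi(M_2)}\circ(\pi\restriction M_1).$$
It fixes each $x\in M_1\cap M_2$, since $\pi(x)\in\pi(M_1)\cap\pi(M_2)$.

(S2) Let $M$ be low, with $M\in N'\in\mathcal N_\delta$. For a target height below $\delta$, apply (S2) to $\pi(M)$ in $\mathcal M$ and copy the result by $\Psi_{N,N'}$. For a target height at least $\delta$, use a member of $\mathcal N$ of that height that includes $N'$.

(S3) Let $M\in Q$ be low and let $\delta_Q=\delta_{Q'}$. Put $M'=\Psi_{Q,Q'}(M)$. If $Q$ is low, then
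$$\pi(M')=\Psi_{\pi(Q),\pi(Q')}(\pi(M))\in\mathcal M.$$
If $Q$ is high, Lemma 3 gives $N'\in\mathcal N_\delta$ with $M\in N'$ and either $N'=Q$ or $N'\in Q$. Then $\Psi_{Q,Q'}$ maps $N'$ isomorphically onto a member of $\mathcal N_\delta$, so $\pi(M')=\pi(M)\in\mathcal M$. ∎

## 4. Rounding into a model

Keep the notation above. The map $\pi$ preserves order on each low model. We need a map into $N$ that also preserves order on a given small set of ordinals.

**Lemma 5.** *Let $a\subseteq\lambda$ be small. Put*
$$S=\bigcup\{M\cap\lambda:M\in\mathcal N\text{ is low}\},\qquad T=S\cup a,\qquad R=T\cap N.$$
*Then $R\in N$. Moreover, there are $E\in N\cap[\lambda]^{\le\theta}$ and $e:T\to E$ such that:*

1. *$e$ is the identity on $R$;*
2. *$e$ is strictly increasing on $a$, and on $M\cap\lambda$ for each low $M\in\mathcal N$;*
3. *for each low $M\in\mathcal N$, the function $e_M:\pi(M)\cap\lambda\to E$ given by $e_M(\pi(x))=e(x)$, for $x\in M\cap\lambda$, belongs to $N$.*

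*Proof.* By Lemma 3, $S\cap N=\bigcup\{M\cap\lambda:M\in\mathcal N\cap N\}$. Hence $R\in N$. Note also that $\pi[S]\subseteq R$.

*Step 1: the ordinals to be rounded.* Let
$$c=\{\min((\lambda\setminus N)\setminus\sup y):\emptyset\ne y\subseteq a\setminus N\}.$$
This set is small, is disjoint from $N$, and includes $a\setminus N$. Moreover,
$$\text{if }x\in\lambda\setminus(N\cup c)\text{ and }c\cap x\neq\emptyset,\text{ then }c\cap x\text{ has a maximum.}\tag{2}$$
Indeed, the maximum is the member of $c$ obtained from $y=(a\setminus N)\cap x$.

*Step 2: rounding and spreading.* Fix an infinite ordinal $\zeta$ with $\operatorname{otp}R<\zeta<\delta$. For $\gamma\in c$, round $\gamma$ down to
$$\sigma_\gamma=\sup\{z+1:z\in R\cap\gamma\}.$$
Using ordinal arithmetic, put
$$u_\gamma=\sigma_\gamma+(\zeta\cdot2)\cdot\operatorname{otp}(c\cap\gamma),\qquad m_\gamma=u_\gamma+\zeta,\qquad J_\gamma=[u_\gamma,\,u_\gamma+\zeta\cdot2).$$
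Since $R\cap\gamma\in N$, all these objects belong to $N$.

We have $\sigma_\gamma\le\gamma$, $[\sigma_\gamma,\sigma_\gamma+\delta)\subseteq N$ and $\gamma\notin N$. Therefore $J_\gamma\subseteq[\sigma_\gamma,\gamma)$. Also, $\sigma_\gamma$ is weakly increasing in $\gamma$. It follows that
$$J_\gamma\text{ lies above }R\cap\gamma,\text{ below }R\setminus\gamma,\text{ and below }J_{\gamma'}\text{ for }\gamma<\gamma'\in c.\tag{3}$$
Let $E=R\cup\bigcup_{\gamma\in c}J_\gamma$. Then $E\in N$ and $|E|\le\theta$.

*Step 3: the map.* Divide $\lambda\setminus c$ into intervals, called *cells*, by putting $x$ and $y$ in the same cell when $c\cap x=c\cap y$.

Set $e(x)=x$ for $x\in R$, and $e(\gamma)=m_\gamma$ for $\gamma\in T\cap c$. For $x\in S\setminus c$, let $C$ be its cell and let $t(x)=\operatorname{otp}(R\cap\pi(x))<\zeta$. Put
$$e(x)=\begin{cases}
m_\gamma+1+t(x),\ \text{ where }\gamma=\max(c\cap x),&\text{if }\pi(x)\text{ is below }C,\\
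\pi(x),&\text{if }\pi(x)\in C,\\
u_\gamma+t(x),\ \text{ where }\gamma=\min(c\setminus x),&\text{if }\pi(x)\text{ is above }C.
\end{cases}$$
If $x\in N$, the middle case applies and gives $e(x)=x$, so the definitions agree. In the first case $x\notin N$ and $c\cap x\neq\emptyset$, so the maximum exists by (2). The first case gives a value in $J_\gamma$ above $m_\gamma$. The third gives a value in $J_\gamma$ below $m_\gamma$. Thus $e:T\to E$, and clause 1 holds.

*Step 4: monotonicity.* By (3), for all $x\in T$ and $\gamma\in c$,
$$x<\gamma\Rightarrow e(x)<m_\gamma,\qquad x>\gamma\Rightarrow e(x)>m_\gamma .$$
So $e(x)<e(y)$ whenever $x<y$ are in $T$ and do not lie in a common cell. Points of $a$ that lie in a cell belong to $R$ and are fixed by $e$. Hence $e$ is strictly increasing on $a$.

Now let $x<y$ lie in one cell and in one low $M\in\mathcal N$. Then $\pi(x)<\pi(y)$, and so $t(x)<t(y)$. If the same case of the definition applies to both, then $e(x)<e(y)$. Otherwise the case for $x$ is listed before the case for $y$. By (3), within a single cell, all values from an earlier case are below all values from a later case. This proves clause 2.

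*Step 5: definability.* Fix a low $M\in\mathcal N$. List the tuples
$$\big(u_\gamma,\ R\cap\gamma,\ \pi[M\cap\gamma],\ \pi[M\cap(\gamma+1)]\big)\qquad(\gamma\in c)$$
in increasing order of $\gamma$, as a sequence of length $\operatorname{otp}c$. The last two entries are initial segments of $\pi(M)\cap\lambda$. So each tuple belongs to $N$, and hence so does the sequence.

For $x\in M\cap\lambda$, this sequence and $\pi(x)$ determine how both $x$ and $\pi(x)$ compare with each member of $c$. Thus Step 3 defines $e_M$ from the sequence, $R$, $\zeta$ and $\pi(M)$. Hence $e_M\in N$. ∎

## 5. The forcing

For a set of models $\mathcal N$ and $i<\kappa$, let
$$S_i(\mathcal N)=\bigcup\{M\cap\lambda:M\in\mathcal N,\ \delta_M\le i\}.$$
A condition in $\mathbb P$ is a tuple $p=(\mathcal N_p,\mathcal A_p,a_p,b_p,\langle w^p_i:i\in b_p\rangle)$ satisfying the following.

- **(P1)** $\mathcal N_p$ is a symmetric system and $\mathcal A_p\subseteq\mathcal N_p$. The sets $a_p\subseteq\lambda$ and $b_p\subseteq\kappa$ are small.
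- **(P2)** For $i\in b_p$, $w^p_i$ is a function from $a_p\cup S_i(\mathcal N_p)$ to $\kappa$.
- **(P3)** If $M\in\mathcal A_p$, $i\in b_p$ and $\delta_M\le i$, then $w^p_i$ is strictly increasing on $M\cap\lambda$.
- **(P4)** If $M\in\mathcal A_p$, $i\in b_p$ and $i<\delta_M$, then $w^p_i\restriction M\in M$.

Members of $\mathcal A_p$ are called *active*. No symmetry is required of $\mathcal A_p$ or of the $w_i^p$. The value $w^p_i(\alpha)$ will be $f_\alpha(i)$.

We put $q\le p$ if:

- each of $\mathcal N_q,\mathcal A_q,a_q,b_q$ includes the corresponding set of $p$;
- $w^q_i\supseteq w^p_i$ for $i\in b_p$;
- $w^q_i$ is strictly increasing on $a_p$ for $i\in b_q\setminus b_p$.

This is a partial order, and $\mathbb P\subseteq H(\lambda)$.

**Lemma 6.** *Let $p\in\mathbb P$.*

1. *$\mathbb P$ is ${<}\theta$-closed.*
2. *For each $\alpha<\lambda$ there is $q\le p$ with $\alpha\in a_q$.*
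3. *If $\alpha<\beta$ are in $a_p$ and $\xi<\kappa$, there are $q\le p$ and $i\in b_q\setminus\xi$ with $w^q_i(\alpha)<i\le w^q_i(\beta)$.*
4. *If $N$ is a model and $p\in N$, there is $q\le p$ with $N\in\mathcal A_q$.*

*Proof.* (1) Take coordinatewise unions. Clause (P4) holds because models are closed under small unions. The other requirements are immediate.

(2) Add $\alpha$ to $a_p$, and set $w_i(\alpha)=0$ wherever it is not yet defined.

(3) Let $X=a_p\cup\bigcup\{M\cap\lambda:M\in\mathcal N_p\}$. Choose $i<\kappa$ above $\xi$, $\operatorname{otp}X$, all members of $b_p$, and all heights in $\mathcal N_p$. Add $i$ to $b_p$. For $x\in X$, put $w_i(x)=\operatorname{otp}(X\cap x)$ if $x<\beta$, and $w_i(x)=i+\operatorname{otp}(X\cap x)$ otherwise. This function is strictly increasing, and (P4) is vacuous at $i$.

(4) Add $N$ to $\mathcal N_p$ and to $\mathcal A_p$. Since $b_p\subseteq\delta_N$, no domain changes. Also $w^p_i\restriction N=w^p_i\in N$ for each $i\in b_p$. ∎

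**Lemma 7.** *$\mathbb P$ has the $\theta^{++}$-c.c.*

*Proof.* Put $W_p=a_p\cup\bigcup\mathcal N_p$, a set of size at most $\theta$. We have $\kappa^\theta=\kappa$. So, by the $\Delta$-system lemma and counting isomorphism types, any $\kappa^+$ conditions include distinct $p,q$ with $b_p=b_q$ and an $\in$-isomorphism $\varphi:W_p\to W_q$ such that:

- $\varphi$ is the identity on $W_p\cap W_q$;
- $\varphi[a_p]=a_q$ and $\mathcal N_q=\{\varphi[M]:M\in\mathcal N_p\}$;
- $w^q_i\circ\varphi=w^p_i$, with equal domains, for each $i\in b_p$.

We claim that $\mathcal N_p\cup\mathcal N_q$ is symmetric. Clause (S2) holds because the two systems have the same heights.

For (S1), let $N,N'\in\mathcal N_p$ have equal height. Then $\varphi\circ\Psi_{N,N'}$ is an isomorphism from $N$ to $\varphi[N']$. Any $x\in N\cap\varphi[N']$ is fixed by $\varphi$, so it lies in $N'$ and is fixed by this isomorphism.

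For (S3), suppose $M\in N\in\mathcal N_p$ and $M\in\mathcal N_q$. Then $M\subseteq W_p\cap W_q$, so $M=\varphi^{-1}[M]\in\mathcal N_p$. The same holds with $p$ and $q$ exchanged. Now (S3) follows from the description of the isomorphisms.

The functions $w^p_i$ and $w^q_i$ have the same restriction to $W_p\cap W_q$. Their union is therefore a function whose restrictions to $W_p$ and $W_q$ are $w^p_i$ and $w^q_i$. So the coordinatewise union of $p$ and $q$ satisfies (P1)–(P4) and extends both. ∎

## 6. Preservation of $\theta^+$

Fix a sufficiently large regular $\chi$. Call $\bar N\prec H(\chi)$ *suitable* if it has size $\theta$, includes $\theta+1$, is closed under small sequences, and contains $\mathbb P$ and $\lambda$. Then $\bar N\cap H(\lambda)$ is a model. Since $\theta^{<\theta}=\theta$, every element of $H(\chi)$ lies in a suitable $\bar N$.

**Lemma 8.** *Let $\bar N$ be suitable and $N=\bar N\cap H(\lambda)$. Suppose $D\in\bar N$, $q\in D\subseteq\mathbb P$ and $N\in\mathcal A_q$. Then $q$ is compatible with some $r\in D\cap N$.*

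*Proof.* Use the notation of Section 3 for $\mathcal N=\mathcal N_q$ and $N$. Apply Lemma 5 with $a=a_q$ to get $S,T,R,E,e$. Let $b_0=b_q\cap\delta$. Choose $\varepsilon<\delta$ above all members of $b_0$ and all heights of low members of $\mathcal N_q$.

**Reflection.** Consider these requirements on a pair $(r,K)$.

- **(R1)** $r\in D$, $\ \mathcal N_q\cap N\subseteq\mathcal N_r$, and $a_r\cap R=a_q\cap N$.
- **(R2)** $K\in\mathcal A_r$, $\ E\subseteq K$, $\ \varepsilon<\delta_K$, and $b_r\cap\delta_K=b_0$.
- **(R3)** For $i\in b_0$, $\ S_i(\mathcal N_r)\cap R=S_i(\mathcal N_q\cap N)$ and $w^r_i\restriction R=w^q_i\restriction N$.

The pair $(q,N)$ satisfies them. For (R3), use Lemma 3 and the inclusion $\operatorname{dom}w^q_i\subseteq T$ for $i\in b_0$.

All the parameters belong to $\bar N$. In particular, $\langle w^q_i\restriction N:i\in b_0\rangle\in N$ by (P4) and closure under small sequences. By elementarity there is such a pair $(r,K)$ in $\bar N$, and hence in $N$. Note that $b_r\subseteq\delta$, and each $w^r_i$ takes values below $\delta$.

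We build a common extension $p^*$ of $q$ and $r$. Its system is the $\mathcal N^*$ of Lemma 4 for $\mathcal M=\mathcal N_r$. Its next three components are
$$\mathcal A_q\cup\mathcal A_r,\qquad a_q\cup a_r,\qquad b_q\cup b_r.$$
It remains to define each $w^*_i$ on $a_q\cup a_r\cup S_i(\mathcal N^*)$ and to verify the requirements.

**Coordinates $i\in b_q\setminus\delta$.** Put $w^*_i=w^q_i$. This has the correct domain, because $a_r$ and all new models are subsets of $U$. Since $N$ is active in $q$, the function $w^q_i$ is strictly increasing on $N\cap\lambda$. This gives (P3) for the active models of $r$, and shows that $w^*_i$ is strictly increasing on $a_r$. All other instances of (P3) and (P4) at $i$ are inherited from $q$.

**Coordinates $i\in b_r$: the part on $q$.** Put $T_i=a_q\cup S_i(\mathcal N_q)$, and define $v_i:T_i\to\kappa$ by
$$v_i=\begin{cases}w^q_i&\text{if }i\in b_0,\\ w^r_i\circ e&\text{if }i\in b_r\setminus b_0.\end{cases}$$
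In the second case $\varepsilon<\delta_K\le i<\delta$, so $T_i=T$. Also, $w^r_i$ is then defined and strictly increasing on $E$, because $E\subseteq K\in\mathcal A_r$. We claim:

- **(V1)** $v_i\restriction N\subseteq w^r_i$.
- **(V2)** $v_i$ is strictly increasing on $M\cap\lambda$ whenever $M\in\mathcal A_q$ and $\delta_M\le i$. If $i\notin b_0$, it is also strictly increasing on $a_q$.
- **(V3)** $v_i\restriction Q\in Q$ whenever $Q\in\mathcal A_q$ and $i<\delta_Q$.

For $i\in b_0$, these follow from (R3) and the fact that $q$ is a condition.

Let $i\notin b_0$. Then (V1) and (V2) follow from clauses 1 and 2 of Lemma 5. In (V3) the model $Q$ is high, since $i>\varepsilon$. By Lemma 3, $T\cap Q$ is the union of $a_q\cap Q$ and the sets $M\cap\lambda$ for low $M\in\mathcal N_q\cap Q$. For each such $M$, equation (1) gives $N'\in\mathcal N_\delta$ with $M\in N'\subseteq Q$. By clause 3 of Lemma 5, $w^r_i\circ e_M\in N$. Therefore
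$$v_i\restriction M=\Psi_{N,N'}(w^r_i\circ e_M)\in N'\subseteq Q.$$
Also, $v_i\restriction(a_q\cap Q)$ is a small subset of $Q$, since its values are below $\delta$. So $v_i\restriction Q$ is a small union of members of $Q$. This proves (V3).

**Coordinates $i\in b_r$: the whole function.** The descriptions of the low models in Section 3 give
$$\begin{aligned}S_i(\mathcal N^*)&=\{x\in U:\pi(x)\in S_i(\mathcal N_r)\},\\ S_i(\mathcal N_q)&=\{x\in U:\pi(x)\in S_i(\mathcal N_q\cap N)\}.\end{aligned}\tag{4}$$
So for $x\in a_q\cup a_r\cup S_i(\mathcal N^*)$ we may define
$$w^*_i(x)=\begin{cases}v_i(x)&\text{if }x\in T_i,\\ w^r_i(\pi(x))&\text{otherwise.}\end{cases}$$
By (4), (R1) and (V1), we have $w^*_i\restriction N=w^r_i$. Hence (P3) and (P4) hold for the active models of $r$. By (V2), clause (P3) holds for the active models of $q$.

It remains to check (P4) for $Q\in\mathcal A_q$ with $i<\delta_Q$.

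*Case 1: $Q$ is low.* Then $i<\varepsilon$, so $i\in b_0$. We show that $Q\cap\operatorname{dom}w^*_i\subseteq T_i$. If $x\in Q\cap a_r$, then $x\in S\cap N\subseteq R$, so $x\in a_q$ by (R1). If $x\in Q\cap S_i(\mathcal N^*)$, then $x\in S$, so by (4) and (R3),
$$\pi(x)\in R\cap S_i(\mathcal N_r)=S_i(\mathcal N_q\cap N).$$
Then (4) gives $x\in S_i(\mathcal N_q)$. Thus $w^*_i\restriction Q=v_i\restriction Q$, which belongs to $Q$ by (V3).

*Case 2: $Q$ is high.* Put $g=w^r_i\restriction S_i(\mathcal N_r)\in N$. By (1),
$$(g\circ\pi)\restriction Q=\bigcup\{\Psi_{N,N'}(g):N'\in\mathcal N_\delta,\ N'\subseteq Q\}\in Q.$$
The function $w^r_i\restriction(a_r\cap Q)$ is a small subset of $Q$, so it also belongs to $Q$. Now $w^*_i\restriction Q$ is obtained from $v_i\restriction Q$ by adding the values of these two functions at points outside its domain. By (V3), $w^*_i\restriction Q\in Q$.

**Conclusion.** We have shown that $p^*$ is a condition, and its functions extend those of $q$ and $r$. The coordinates new to $q$ are those in $b_r\setminus b_0$. There $w^*_i$ is strictly increasing on $a_q$, by (V2). The coordinates new to $r$ are those in $b_q\setminus\delta$. There $w^*_i$ is strictly increasing on $a_r$, as shown above. Hence $p^*\le q,r$. ∎

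## 7. Proof of Theorem A

Let $\bar N$ be suitable, let $N=\bar N\cap H(\lambda)$, and let $p\in\mathbb P\cap\bar N$. By Lemma 6(4), there is $p'\le p$ in which $N$ is active. If $D\in\bar N$ is dense, any extension of $p'$ has a further extension $q\in D$. By Lemma 8, $q$ is compatible with a member of $D\cap\bar N$. Thus $p'$ is $(\bar N,\mathbb P)$-generic. For $\theta=\omega$ this proves properness.

In general, if $\dot h\in\bar N$ names a function from $\theta$ to $\kappa$, then $p'$ forces $\operatorname{ran}\dot h\subseteq\delta_N$. Since $\bar N$ can be chosen to contain any given $p$ and $\dot h$, the cardinal $\kappa$ remains regular. Together with Lemmas 6(1) and 7, this shows that all cardinals and cofinalities are preserved.

Let $G$ be generic and put $B=\bigcup_{p\in G}b_p$. By Lemma 6(2) and (3), $B$ is unbounded in $\kappa$. For $\alpha<\lambda$ define $f_\alpha:B\to\kappa$ by
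$$f_\alpha(i)=w^p_i(\alpha)\quad\text{for any }p\in G\text{ with }\alpha\in a_p\text{ and }i\in b_p .$$
This is well defined and total, by Lemma 6(2) and the directedness of $G$.

Given $\alpha<\beta<\lambda$, choose $p\in G$ with $\alpha,\beta\in a_p$. By the definition of the order on $\mathbb P$,
$$\{i\in B:f_\alpha(i)\ge f_\beta(i)\}\subseteq b_p,$$
and $b_p$ is small.

Put $X_\alpha=\{i\in B:f_\alpha(i)\ge i\}$. For $\alpha,\beta,p$ as above, $X_\alpha\setminus X_\beta\subseteq b_p$. By Lemma 6(3), $X_\beta\setminus X_\alpha$ is unbounded in $\kappa$. Identifying $B$ with $\kappa$ by its increasing enumeration gives both $\theta$-chains of length $\lambda$.

Finally, assume GCH in the ground model. Then $|\mathbb P|=\lambda=\lambda^\kappa$. By Lemma 7 there are at most $\lambda$ nice names for subsets of $\kappa$. The $X_\alpha$ are distinct, so $2^\kappa=\lambda$ in the extension. ∎

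## References

- **[AG]** D. Asperó and C. Gallart, *Strong chains of subsets of $\omega_1$ of length $\omega_3$*, preprint. (Cited from memory; not used in the proofs.)
- **[AM]** D. Asperó and M. A. Mota, *Forcing consequences of PFA together with the continuum large*, Trans. Amer. Math. Soc. 367 (2015); arXiv:1203.1235.
- **[In]** T. Inamdar, *On strong chains of sets and functions*, arXiv:2210.01505.
- **[Ir]** B. Irrgang, *On $\omega_3$-chains in $P(\omega_1)$ mod finite*, arXiv:0811.0548.
- **[K1]** P. Koszmider, *On the existence of strong chains in $\wp(\omega_1)/\mathrm{Fin}$*, J. Symbolic Logic 63 (1998).
- **[K2]** P. Koszmider, *On strong chains of uncountable functions*, Israel J. Math. 118 (2000).
- **[S1]** S. Shelah, *On long increasing chains modulo flat ideals*, Math. Log. Q. 56 (2010); arXiv:0705.4130.
- **[S2]** S. Shelah, *The generalized continuum hypothesis revisited*, Israel J. Math. 116 (2000).
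- **[T]** S. Todorcevic, *Directed sets and cofinal types*, Trans. Amer. Math. Soc. 290 (1985).
- **[VV]** B. Veličković and G. Venturi, *Proper forcing remastered*, arXiv:1110.0610.
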